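# On the stability of periodic breathers and multiphase solutions of the focusing mKdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the nonlinear orbital stability of periodic multiphase (finite-gap) solutions of the focusing modified Korteweg–de Vries (mKdV) and Gardner equations, for any number of phases and any amplitude. Such a solution is stable if and only if it is a strict local minimizer of a conserved functional. This happens if and only if every non-real multiple periodic or antiperiodic eigenvalue of its Lax operator is double and lies inside a spectral band on the imaginary axis. No borderline case is excluded. We deduce that the solutions stable under all subharmonic perturbations are exactly those with purely imaginary branch points. We also settle two conjectures of Alejo, Muñoz and Palacios. All periodic breathers of Kevrekidis, Khare, Saxena and Herring are stable under perturbations of the same period, contrary to the first conjecture. The periodic breathers with nonzero mean are stable, as the second one predicts.

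## 1. Introduction

Solitons and breathers of the mKdV equation solve elliptic equations, because they are critical points of combinations of conserved quantities. On the circle, critical points of this kind form a large family, with any number of independent phases. Some are stable and some are not. The aim of this paper is to decide which.

### 1.1. Setting of the problem

We consider real solutions of
$$q_t+q_{xxx}+6q^2q_x=0,\qquad x\in\mathbb T=\mathbb R/L\mathbb Z. \tag{1.1}$$
The function $u=\sqrt2q$ solves $u_t+(u_{xx}+u^3)_x=0$. Adding a constant and changing frame turns this into the Gardner equation $u_t+(u_{xx}+\mu u^2+u^3)_x=0$, so all our results apply to that equation too. The flow of (1.1) is global and continuous on $H^s(\mathbb T)$ for every integer $s\ge0$; see [B], and [F] for $s=0$.

Let $\sigma_1,\sigma_3$ be the Pauli matrices and $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Equation (1.1) is the compatibility condition of $\psi_x=U\psi$, $\psi_t=V\psi$, where
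$$U=-\tfrac i2\lambda\sigma_3+qJ,\qquad V=\big(-\tfrac i2\lambda^3+i\lambda q^2\big)\sigma_3+i\lambda q_x\sigma_1+(\lambda^2q-q_{xx}-2q^3)J .$$
Let $\Phi_x=U\Phi$, $\Phi(0)=I$. The monodromy matrix is $M_q(\lambda)=\Phi(L,\lambda)$, and the *discriminant* $\Delta_q=\frac12\operatorname{tr}M_q$ is conserved. The zeros of $\Delta_q^2-1$ are the periodic and antiperiodic eigenvalues.

We write the elliptic equations of [L, N] in Lax form. Let $\mathcal M_n$ be the affine space of matrices
$$X=-ia\,\sigma_3+ib\,\sigma_1+cJ,$$
where $a,b,c$ are real polynomials in $\lambda$ such that:

- $a$ is monic of degree $n$, and $b,c$ have degree less than $n$;
- $a,b$ have the parity of $n$, and $c$ has the opposite parity.

The equation $X_x=[U,X]$ reads
$$a_x=-2qb,\qquad b_x=2qa-\lambda c,\qquad c_x=\lambda b. \tag{1.2}$$
It forces $2q$ to be the coefficient of $\lambda^{n-1}$ in $c$. Thus (1.2) is an autonomous system on $\mathcal M_n$, and each initial value $X$ *generates* a smooth potential $q$. The polynomial
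$$S=a^2+b^2+c^2=-X^2$$
is independent of $x$. We denote its level set by $\mathcal M(S)\subset\mathcal M_n$.

**Definition 1.1.** A *multiphase solution* is a solution of (1.1) whose initial value is generated by an $L$-periodic solution $X$ of (1.2) for which $S$ has simple zeros. These zeros are its *branch points*. Its *phase torus* $\mathcal T$ is the set of potentials generated by the connected component of $X(0)$ in $\mathcal M(S)$.

These are the classical theta-function solutions, and $\mathcal T$ is the $\lfloor n/2\rfloor$-dimensional torus of their phase shifts [BBEIM]. Traveling waves correspond to $n=2,3$. We call $\mathcal T$ *orbitally stable in $H^s$* if for each $\varepsilon>0$ there is $\delta>0$ such that every solution starting within $\delta$ of $\mathcal T$ stays within $\varepsilon$ of $\mathcal T$ for all time, distances being measured in $H^s(\mathbb T)$.

### 1.2. Periodic breathers and their stability

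On the line, mKdV breathers are stable [AM]. On the circle, all finite-gap solutions of KdV are stable [ND], but there the Lax operator is self-adjoint. For (1.1) it is not, and both behaviors occur already among traveling waves. Dnoidal waves are stable [A, DN], while cnoidal waves lose stability at a critical modulus [DN, AN]. Ling and Sun studied subharmonic perturbations of these waves [LS1] and, recently, a family of two-phase solutions [LS2].

Ercolani, Forest and McLaughlin [EFM] related non-real double eigenvalues to homoclinic instabilities for sine-Gordon; see [LM] for NLS. Kappeler and Topalov [KT] constructed action-angle variables for focusing NLS near potentials whose periodic eigenvalues are all simple. To our knowledge, no criterion for the nonlinear stability of multiphase solutions of (1.1) was available for an arbitrary number of phases.

Alejo, Muñoz and Palacios [AMP] considered two families of periodic breathers. For the KKSH breathers of [KKS, KKSH], they obtained stability under two spectral assumptions and a sign condition $HG>0$. They found numerically that $HG<0$ in part of the parameter range, and conjectured instability there. They also constructed breathers with nonzero mean, and conjectured that these are as stable as the constant solutions.

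### 1.3. Main results

We call a non-real zero $\kappa$ of $\Delta^2-1$ *elliptic* if it is purely imaginary, has multiplicity two, and $|\Delta|\le1$ on a segment of the imaginary axis around $\kappa$.

**Theorem 1.2.** *Let $q$ be a multiphase solution with phase torus $\mathcal T$. The following are equivalent.*

*(a) $\mathcal T$ is orbitally stable in $H^s$ for one, or for every, integer $s\ge0$.*

*(b) $\mathcal T$ is a strict local minimizer of the conserved functional*
$$\Lambda[v]=\int_0^1|\Delta_v(\lambda)-\Delta_q(\lambda)|^2d\lambda ,$$
*that is, $\Lambda>0$ on $\mathcal U\setminus\mathcal T$ for some $L^2$-neighborhood $\mathcal U$ of $\mathcal T$.*

*(c) Every non-real multiple zero of $\Delta_q^2-1$ is elliptic.*

*If these conditions fail, there are $\varepsilon_0>0$, smooth solutions $v_j$ and times $t_j>0$ such that $v_j(0)$ approaches $\mathcal T$ in $C^\infty$, while $\operatorname{dist}_{L^2}(v_j(t_j),\mathcal T)\ge\varepsilon_0$.*

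Only finitely many zeros have to be examined in (c). Real zeros never cause instability, whatever their multiplicity. Non-real ones that are not elliptic always do, even if the associated linear growth rate is zero.

**Corollary 1.3.** *If all branch points of $q$ are purely imaginary, then $\mathcal T$ is orbitally stable under perturbations of period $jL$ for every $j\ge1$. Otherwise it is unstable for all sufficiently large $j$.*

**Theorem 1.4.** *Every KKSH breather is orbitally stable in $H^s(\mathbb T)$, $s=0,1,2,\dots$, modulo its two phase shifts. It is unstable under perturbations of period $jL$ for all large $j$.*

Thus the instability conjectured in [AMP, Section 6.4] never occurs.

**Theorem 1.5.** *The periodic breathers with nonzero mean of [AMP, Section 7] are orbitally stable in $H^s$, $s=0,1,2,\dots$, modulo their two phase shifts, under perturbations whose period is any common period of the two phases.*

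The stability proof combines the compactness of isospectral sets, in the spirit of [KT, KVZ], with a sign argument on the imaginary axis. The instability proof uses Bäcklund transformations, as in [EFM, LM], and must overcome a possibly vanishing growth rate. For this we deform the spectral curve while keeping the period fixed, as in [GS], and show that the rate cannot vanish identically. The obstruction is a common zero of two Abelian differentials. This obstruction is familiar from Krichever's nondegeneracy theorem for KdV (see [BK]), where such zeros do not exist. Here we prove that they cannot persist under deformation.

### 1.4. Organization of this paper

Section 2 contains preliminaries, and Section 3 the stability argument. Section 4 studies deformations of the spectral curve. In Section 5 we prove Theorem 1.2 and Corollary 1.3. Sections 6 and 7 treat the two families of breathers.

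## 2. Preliminaries

### 2.1. The monodromy matrix

For real $v\in L^2(\mathbb T)$, the matrix $M_v$ is entire in $\lambda$ and continuous in $v$, locally uniformly in $\lambda$. Moreover [GK],
$$M_v(\lambda)=e^{-i\lambda L\sigma_3/2}+o\big(e^{L|\operatorname{Im}\lambda|/2}\big),\qquad |\lambda|\to\infty. \tag{2.1}$$
Write
$$N_v:=M_v-\Delta_v=-iN_1\sigma_3+iN_2\sigma_1+N_3J.$$
We have $M(\bar\lambda)^*=M(\lambda)^{-1}$ and $\overline{M(-\bar\lambda)}=M(\lambda)$. Hence $\Delta$ and the $N_j$ are real on $\mathbb R$, the functions $\Delta,N_3$ are even, and $N_1,N_2$ are odd. Since $\det M=1$,
$$1-\Delta^2=N_1^2+N_2^2+N_3^2. \tag{2.2}$$

**Lemma 2.1.** *If $q_j\to q$ in $L^2$ and $\Delta_{v_j}=\Delta_{q_j}$, then a subsequence of $v_j$ converges in $L^2$ to some $v$ with $\Delta_v=\Delta_q$.*

*Proof.* Let $\|v\|_2\le r$ and let $\eta$ be large in terms of $r$. The operator $(\eta+\partial_x)^{-1}:L^2\to L^\infty$ has norm $O(\eta^{-1/2})$. By contraction, the equation
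$$\Gamma=-(\eta+\partial_x)^{-1}(v+v\Gamma^2)$$
has a real periodic solution with $\|\Gamma\|_\infty=O_r(\eta^{-1/2})$. Then $(1,\Gamma)^T\exp(\eta x/2+\int_0^xv\Gamma)$ solves $\psi_x=U\psi$ at $\lambda=i\eta$. Therefore $\Delta_v(i\eta)=\cosh(\eta L/2+\int v\Gamma)$, and $\Delta_v$ determines
$$-\eta\int v\Gamma=\sum_\xi\frac{\eta^2}{\eta^2+\xi^2}|\hat v(\xi)|^2+O_r(\eta^{-1}).$$
Letting $\eta\to\infty$ gives $\|v_j\|_2=\|q_j\|_2$. Subtracting, we get, uniformly in $j$,
$$\sum_\xi\frac{\xi^2}{\eta^2+\xi^2}|\hat v_j|^2=\sum_\xi\frac{\xi^2}{\eta^2+\xi^2}|\hat q_j|^2+O(\eta^{-1}).$$
The right side tends to zero uniformly in $j$ as $\eta\to\infty$, so $(v_j)$ is precompact. ∎

### 2.2. Level sets

We call $X\in\mathcal M_n$ *reduced* if $X(\lambda)\ne0$ for all $\lambda\in\mathbb C$. This holds when $S$ has simple zeros, and it implies $S>0$ on $\mathbb R$.

**Lemma 2.2.** *The map $X\mapsto S$, from $\mathcal M_n$ to the real even monic polynomials of degree $2n$, is proper. It is a submersion at every reduced $X$. Near such a point, $\mathcal M(S)$ is a manifold of dimension $\lfloor n/2\rfloor$.*

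*Proof.* Properness follows from $a^2,b^2,c^2\le S$ on $\mathbb R$. If $X$ is reduced, then $a,b,c$ have no common zero. So any real even polynomial of degree at most $2n-2$ can be written as $a\dot a+b\dot b+c\dot c$. Reducing $\dot b,\dot c$ modulo $a$, we may assume that they have degree less than $n$, and then $\deg\dot a\le n-2$. Taking the even part of the identity gives the correct parities. Finally, $\dim\mathcal M_n=n+\lfloor n/2\rfloor$. ∎

For large $|\lambda|$ put $y=\sqrt S=\lambda^n(1+O(\lambda^{-2}))$. The eigenvectors of $X(x,\lambda)$ for the eigenvalues $\mp iy$ are the columns of a matrix $\Psi(x,\lambda)=I+O(\lambda^{-1})$. The first column is $(1,\Gamma)^T$, where
$$\Gamma=\frac{c-ib}{i(a+y)}=\frac q{i\lambda}+O(\lambda^{-2}). \tag{2.3}$$
Since $X(x)=\Phi(x)X(0)\Phi(x)^{-1}$, the eigenlines are transported by $\Phi$. This gives
$$\Phi(L)\Psi(0)=\Psi(L)\exp\big(-\tfrac i2\lambda L\sigma_3+O(\lambda^{-1})\big), \tag{2.4}$$
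with a diagonal exponent.

If $X$ is reduced and $L$-periodic, then $M_q$ commutes with $X(0)$. Hence $N_q=FX(0)$ with $F$ entire and real on $\mathbb R$, and
$$\Delta^2+F^2S=1,\qquad \Delta-iFy=\exp\big(-\tfrac i2\lambda L+O(\lambda^{-1})\big). \tag{2.5}$$
We call $S$ *admissible* if there are entire functions $\Delta,F$, real on $\mathbb R$, satisfying (2.5). In that case Rouché's theorem shows that $\Delta^2-1$ has exactly $4j+2$ zeros in $|\lambda|<(2j+1)\pi/L$ for large $j$. It also shows that $F$ has only finitely many non-real zeros.

**Lemma 2.3.** *Let $S$ be admissible. The potentials generated by $\mathcal M(S)$ are exactly the real $v\in L^2(\mathbb T)$ such that $\Delta_v=\Delta$ and $N_v/F$ is entire. The correspondence $X=N_v/F$ is a homeomorphism. This set of potentials is compact in $C^\infty(\mathbb T)$ and invariant under (1.1).*

*Proof.* Let $X\in\mathcal M(S)$. The matrix $\Phi(L)(\Delta+FX)^{-1}$ is entire, and by (2.4) and (2.5) it tends to $I$ at infinity. So $\Phi(L)=\Delta+FX$. This matrix commutes with $X$, hence $X(L)=X(0)$.

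Conversely, suppose that $\Delta_v=\Delta$ and $X=N_v/F$ is entire. By (2.1) and (2.5), $X=O(|\lambda|^n)$ on the circles $|\lambda|=(2j+1)\pi/L$, and $\lambda^{-n}X\to-i\sigma_3$ as $\lambda\to i\infty$. The symmetries of $N_v$ then give $X\in\mathcal M(S)$. The same holds for every translate of $v$. Thus $X(x)=\Phi(x)X\Phi(x)^{-1}$ is a solution of (1.2) in $\mathcal M_n$, and $X$ generates $v$.

Both directions are continuous, and $\mathcal M(S)$ is compact. Finally $N_{v(t)}=GN_{v(0)}G^{-1}$, where $G_t=V|_{x=0}G$, $G(0)=I$. Since $G$ is entire with determinant one, invariance follows. ∎

From now on we identify $\mathcal M(S)$ with this set of potentials.

### 2.3. Bäcklund transformations

We use the dressing form of the Bäcklund transformation; see, for example, [TU]. Let $Z$ be a finite subset of the upper half-plane, invariant under $\kappa\mapsto-\bar\kappa$, and put
$$\chi(\lambda)=\prod_{\kappa\in Z}\frac{\lambda-\kappa}{\lambda-\bar\kappa}.$$
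Let $\ell=(\ell_\kappa)_{\kappa\in Z}$ be lines in $\mathbb C^2$ with $\ell_{-\bar\kappa}=\overline{\ell_\kappa}$. There is a unique rational matrix $D(\lambda)$, holomorphic in the upper half-plane and unitary on $\mathbb R$, such that
$$D(\infty)=I,\qquad\det D=\chi,\qquad\ker D(\kappa)=\ell_\kappa .$$
It depends smoothly on the lines.

Let $q$ be a smooth $L$-periodic solution, and suppose that $M_q(\kappa)\ell_\kappa=\ell_\kappa$ at $t=0$. Transport each $\ell_\kappa$ by the Lax pair at $\lambda=\kappa$, and form $D(t,x,\lambda)$. Then $\psi\mapsto D\psi$ maps the Lax pair of $q$ to that of a smooth, real, $L$-periodic solution $\mathcal B(q,\ell)$. The new monodromy matrix is $DM_qD^{-1}$, so the discriminant is unchanged. At a fixed time, $\mathcal B(q,\ell)$ depends continuously on $(q,\ell)$ in $C^\infty$.

We record two elementary facts.

**(B1)** The matrix $\chi D^{-1}$ is of the same type as $D$, with kernels $\operatorname{ran}D(\kappa)$. So the transformation with these lines inverts $\mathcal B(\cdot,\ell)$.

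**(B2)** Let $Y$ be holomorphic at $\kappa$. The residue of $D^{-1}$ at $\kappa$ has range $\ell_\kappa$ and kernel $\operatorname{ran}D(\kappa)$. Hence $DYD^{-1}$ is holomorphic at $\kappa$ if $Y(\kappa)$ preserves $\ell_\kappa$. Otherwise it has a simple pole, whose residue has kernel $\operatorname{ran}D(\kappa)$.

## 3. Variational characterization and stability

In this section $S$ may have multiple zeros.

**Proposition 3.1.** *Let $S$ be admissible, and suppose that every non-real zero of $F$ is an elliptic zero of $\Delta^2-1$. Then each open and closed subset $\mathcal T$ of $\mathcal M(S)$ is a strict local minimizer of $\Lambda$.*

*Proof.* By analyticity, $\Lambda[v]=0$ if and only if $\Delta_v=\Delta$. So let $v_j\to q\in\mathcal T$ in $L^2$ with $\Delta_{v_j}=\Delta$. We must show that $v_j\in\mathcal T$ for large $j$. By Lemma 2.3, it suffices to show that $N_{v_j}/F$ is entire.

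On the real axis, (2.2) gives $N_1^2+N_2^2+N_3^2=F^2S$. Hence $N_{v_j}/F$ has no real poles.

Let $\kappa$ be one of the finitely many non-real zeros of $F$. It is simple, because $1-\Delta^2=F^2S$ has a double zero there. Choose a segment $I\subset i\mathbb R$ centered at $\kappa$ such that $\Delta^2<1$ on $I\setminus\{\kappa\}$. On $I$ the functions $N_1,N_2$ are imaginary and $N_3$ is real. So, for any potential with discriminant $\Delta$,
$$N_3^2=|N_1|^2+|N_2|^2+(1-\Delta^2)\quad\text{on }I. \tag{3.1}$$

For the potential $q$ we have $N_3(\kappa)=0$, and by (3.1) this zero is simple. Thus $N_3$ has opposite signs at the two ends of $I$. The same is true for $v_j$ when $j$ is large, so the function $N_3$ of $v_j$ vanishes somewhere in $I$. By (3.1) it can only vanish at $\kappa$, and then $N_1(\kappa)=N_2(\kappa)=0$ as well. Hence $N_{v_j}/F$ is holomorphic at $\kappa$. ∎

**Lemma 3.2.** *If a compact set $\mathcal T\subset\mathcal M(S)$ is a strict local minimizer of $\Lambda$, it is orbitally stable in $H^s$ for every integer $s\ge0$.*

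*Proof.* Suppose that stability fails for $s=0$. Then, for some arbitrarily small $\varepsilon>0$, there are solutions with $v_j(0)\to q\in\mathcal T$ and $\operatorname{dist}(v_j(t_j),\mathcal T)=\varepsilon$. By Lemma 2.1, a subsequence of $v_j(t_j)$ converges to a zero of $\Lambda$ at distance $\varepsilon$ from $\mathcal T$. This is a contradiction.

For $s\ge1$ we use the classical conserved quantities $H_s[v]=\int(\partial_x^sv)^2+G_s[v]$. Here $G_s$ is weakly sequentially continuous on $H^s$, and $H_0,\dots,H_s$ control the $H^s$ norm. On smooth potentials they are determined by $\Delta$, so they are constant on $\mathcal T$.

Let $v_j(0)$ approach $\mathcal T$ in $H^s$, and let $t_j$ be arbitrary. By the case $s=0$, a subsequence of $v_j(t_j)$ converges weakly in $H^s$ to some $q\in\mathcal T$. Since $H_s[v_j(t_j)]\to H_s[q]$, the convergence is strong. ∎

## 4. Analysis of the spectral curve

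### 4.1. The curve and the growth rate

Let $S$ be admissible with simple zeros, and $n\ge1$. Put $z=\lambda^2$ and $g=\lfloor n/2\rfloor$. Define $W$, $w$ and $f$ by
$$\begin{aligned}W(z)&=S(\lambda),& w&=y,& F(\lambda)&=f(z)&&(n\text{ odd}),\\ W(z)&=zS(\lambda),& w&=\lambda y,& F(\lambda)&=\lambda f(z)&&(n\text{ even}).\end{aligned}$$
Then $W$ is a real monic polynomial of degree $2g+1$ with simple zeros. The functions $\Delta$ and $f$ are entire in $z$, and $\Delta^2+f^2W=1$.

Let $\mathcal C$ be the compact curve $w^2=W(z)$. It has genus $g$ and one point at infinity, with local parameter $1/\lambda$. We normalize all Abelian integrals to be odd in $\lambda$ near infinity.

Define $p$ by $\Delta-ifw=e^{-iLp/2}$. By (2.5), $p=\lambda+O(\lambda^{-1})$. Therefore
$$dp=\frac{P(z)\,dz}{2w},\qquad \Delta=\cos\frac{Lp}2,\qquad f=\frac{\sin(Lp/2)}{w}, \tag{4.1}$$
where $P$ is a real monic polynomial of degree $g$. The periods of $dp$ lie in $(4\pi/L)\mathbb Z$. Differentiating $fw=\sin(Lp/2)$, we find
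$$\tfrac L2\Delta P=2f'W+fW'. \tag{4.2}$$
So the common zeros of $P$ and $W$ are the common zeros of $f$ and $W$. Also, a zero of $f$ at which $W\neq0$ is simple if and only if $P\ne0$ there.

In these terms, condition (c) of Theorem 1.2 reads:

**(c′)** *Every zero of $f$ outside $[0,\infty)$ is real and simple, and $W>0$ there.*

An Abelian integral without poles and with real periods is constant. Consequently there is a unique Abelian integral $\Omega$ with real periods, no finite poles, and $\Omega=\lambda^3+O(\lambda^{-1})$. We have
$$d\Omega=\frac{3Q(z)\,dz}{2w},$$
where $Q$ is real and monic of degree $g+1$, and depends real-analytically on $W$. The function $\operatorname{Im}\Omega$ is single-valued and odd in $w$.

**Lemma 4.1.** *Let $q(t)\in\mathcal M(S)$ solve (1.1). Let $\psi\neq0$ solve $\psi_t=V\psi$ at $x=0$, with $X\psi=-iy\psi$ at $t=0$, where $y^2=S(\lambda)$. Then*
$$t^{-1}\log|\psi(t)|\to\tfrac12\operatorname{Im}\Omega(z,w)\qquad\text{as }t\to-\infty .$$

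*Proof.* Regard $h_t=\log(|\psi(t)|/|\psi(0)|)$ as a function on the affine curve $y^2=S(\lambda)$. Since $X(t)$ stays in a compact set of reduced matrices, $h_t/t$ is locally bounded for $|t|\geq1$.

For the same reason, the eigenline of $X(t)$ has local holomorphic sections whose norms are bounded above and below, uniformly in $t$. The vector $\psi(t)$ is a nonvanishing holomorphic multiple of such a section. So locally $h_t$ is a harmonic function plus $O(1)$. Hence the family $h_t/t$ has locally uniform limits along subsequences, and each limit $h$ is harmonic.

Since $\operatorname{tr}V=0$, the function $h$ is odd in $y$. By (2.3), $V_{11}+V_{12}\Gamma=-\frac i2\lambda^3+O(1)$, so $h=\frac12\operatorname{Im}\lambda^3+O(1)$ near infinity on the sheet $y\sim\lambda^n$. Thus $h-\frac12\operatorname{Im}\Omega$ is bounded, harmonic and odd, and therefore zero. ∎

### 4.2. Deformations that preserve the period

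Consider the real monic pairs near $(W,P)$, of the same degrees. Let $\mathcal L$ be the set of those for which $P\,dz/2w$ has the same periods as at the given pair. On $\mathcal L$, the formulas (4.1) define real entire functions $\Delta$ and $f$ of $z$, and (4.2) holds. A dot will denote the derivative at fixed $z$ along a curve in $\mathcal L$.

**Lemma 4.2.** *$\mathcal L$ is a real-analytic manifold. Let $d=\gcd(P,W)$. For every real polynomial $A$ of degree at most $g$ that is divisible by $d$, there is a tangent vector with $\dot p=A/w$. It can be chosen with $\dot W=0$ at the zeros of $d$, and it is unique if $d=1$.*

*Proof.* By conjugation symmetry, the period map takes values in a fixed real vector space of dimension $2g$. The variation of $dp$ is
$$\frac{E\,dz}{2w^3},\qquad E=\dot PW-\tfrac12P\dot W .$$
As $(\dot P,\dot W)$ varies, $E$ runs over all real multiples of $d$ of degree at most $3g$. These form a space of dimension $3g+1-\deg d$.

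Such a differential is odd in $w$. It is regular at infinity, and has at most double poles at the zeros of $W/d$. So it is exact if and only if it is the differential of $A/w$, with $\deg A\le g$ and $d\mid A$. The exact ones form a space of dimension $g+1-\deg d$. The period map therefore has rank $2g$, and every such $A$ occurs.

The vectors with $E=0$ are $(\dot P,\dot W)=(CP/d,\,2CW/d)$, with $\deg C<\deg d$. Since $W/d$ does not vanish at the zeros of $d$, we can use them to make $\dot W$ vanish there. ∎

We call a zero $z_*$ of $f$ *hyperbolic* if it is simple, $W(z_*)\ne0$, and the points $(z_*,\pm w_*)$ of $\mathcal C$ are not real. The last condition means that $z_*\notin\mathbb R$ or $W(z_*)<0$. Hyperbolic zeros persist under small deformations.

**Lemma 4.3.** *Suppose that a zero $z_0$ of $f$ violates (c′). Then there are points of $\mathcal L$, arbitrarily close to $(W,P)$, at which $P$ and $W$ are coprime and $f$ has a hyperbolic zero arbitrarily close to $z_0$.*

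*Proof.* Take an analytic curve in $\mathcal L$, with parameter $\tau$, whose tangent vector has $A=d$ and $\dot W=0$ at the zeros of $d$. By (4.1),
$$\dot f=\frac L2\,\Delta\,\frac dW-\frac12\,f\,\frac{\dot W}W .$$
Let $z_1$ be any zero of $f$, of multiplicity $m$. By (4.2), either $W(z_1)\neq0$ or $d(z_1)=0$. In both cases $\dot W/W$ is regular at $z_1$, and $d/W$ is regular and nonzero there. Since $\Delta(z_1)=\pm1$, we get $\dot f(z_1)\ne0$.

For small $\tau\ne0$, the zero $z_1$ therefore splits into $m$ simple zeros
$$z_1+(C\tau)^{1/m}(1+o(1)),\qquad C\ne0,$$
where $C$ is real if $z_1$ is real. A zero of $W$ located at $z_1$ moves only by $O(\tau^2)$. Hence the deformed $f$ and $W$ have no common zero, and the deformed $P$ and $W$ are coprime.

Now take $z_1=z_0$. There are three cases.

- If $z_0\notin\mathbb R$, the new zeros are not real.
- If $z_0\in\mathbb R$ and $m\ge2$, some of the new zeros are not real for a suitable sign of $\tau$.
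- If $z_0\in\mathbb R$ and $m=1$, then $W(z_0)\le0$. When $W(z_0)<0$, the new zero is hyperbolic. When $W(z_0)=0$, the deformed $W$ takes the value $W'(z_0)C\tau+O(\tau^2)$ at the new zero, which is negative for one sign of $\tau$. ∎

### 4.3. The growth rate does not vanish identically

The next result is the key to the borderline cases.

**Proposition 4.4.** *Let $\mathcal O\subset\mathcal L$ be a nonempty open set on which $P$ and $W$ are coprime. Let $z_*$ be a hyperbolic zero of $f$ depending continuously on the point of $\mathcal O$. Then $\operatorname{Im}\Omega(z_*)$ does not vanish identically on $\mathcal O$.*

*Proof.* Suppose that it does. For the tangent vector with $\dot p=A/w$, let $\Theta_A$ be the derivative of $\Omega$ at fixed $p$:
$$\Theta_A=\dot\Omega-\frac{d\Omega}{dp}\,\dot p=\dot\Omega-\frac{3QA}{Pw}.$$
This is an Abelian integral with real periods. It is holomorphic wherever $p$ is a local coordinate, which includes the zeros of $W$. Over the zeros of $P$, it has the principal parts of $-3QA/(Pw)$. If $\deg A<g$, it is $O(\lambda^{-1})$ at infinity.

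The value $p(z_*)\in(2\pi/L)\mathbb Z$ is locally constant on $\mathcal O$. So our assumption gives
$$\operatorname{Im}p(z_*)=\operatorname{Im}\Omega(z_*)=\operatorname{Im}\Theta_A(z_*)=0\quad\text{for all }A. \tag{4.3}$$

*Step 1: $P$ and $Q$ have a common zero at every point of $\mathcal O$.* Suppose that they are coprime at some point. For $C=1$ and for $C=z$, choose a real polynomial $A$ of degree less than $g$ with
$$-3QA\equiv WC\pmod P.$$
Then $\Theta_A-wC/P$ has real periods and no finite poles. At infinity it is odd in $\lambda$ and $O(\lambda^3)$, with a real principal part. It is therefore a real linear combination of $p$ and $\Omega$.

Recall that $P(z_*)\neq0$. By (4.3), both $w/P$ and $zw/P$ are real at $z_*$. Since $w_*\ne0$, it follows that $z_*$ is real, and then that $w_*$ is real. This contradicts hyperbolicity.

*Step 2: a common zero cannot persist.* Shrink $\mathcal O$ so that the monic polynomial $e=\gcd(P,Q)$ has constant degree, which is at least one. Then $e$ is real and depends analytically on the point. Consider the vector field on $\mathcal O$ given by $A=P/e$, and one of its integral curves, with parameter $\tau$.

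For this $A$, the integral $\Theta_A=\dot\Omega-3(Q/e)/w$ has no poles and vanishes at infinity. Hence $\Theta_A=0$. In other words, *near infinity, $\Omega$ is a function of $p$ that does not depend on $\tau$.*

Expand the meromorphic functions on $\mathcal C_\tau$ as Laurent series in $1/p$. They form a subfield $K_\tau$ of $\mathbb C((1/p))$. It contains
$$u=\frac{d\Omega}{dp},\qquad u_1=\frac{du}{dp},$$
and these two series are independent of $\tau$.

We claim that $K_\tau=\mathbb C(u,u_1)$. The inclusion $\mathbb C(u,u_1)\subset K_\tau$ corresponds to a finite covering $\pi:\mathcal C_\tau\to\mathcal C'$. The differential $dp=du/u_1$ is the pull-back of a differential on $\mathcal C'$, which must have a pole at $\pi(\infty)$, say of order $m$. All preimages of that point are poles of $dp$. But $dp$ has only one pole, and it is double. So $\pi$ is totally ramified at $\infty$, and
$$2=(m-1)\deg\pi+1 .$$
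This forces $\deg\pi=1$, which proves the claim.

The series $z_\tau(p)$ and $z_0(p)$, which express $z$ on $\mathcal C_\tau$ and on $\mathcal C_0$, thus belong to the same function field. Each has its only pole at the place $p=\infty$, and each equals $p^2+O(1)$ there. So their difference is constant. On the other hand, the derivative of $z$ at fixed $p$ is
$$-\frac{\dot p}{dp/dz}=-\frac{2A}P=-\frac2{e(z)},$$
which is not constant. This contradiction ends the proof. ∎

## 5. Proof of the Main Theorem

For a multiphase solution, the multiple zeros of $\Delta^2-1=-F^2S$ are the zeros of $F$. By Lemma 2.2, $\mathcal T$ is open and closed in $\mathcal M(S)$. So Proposition 3.1 gives (c) ⇒ (b), and Lemma 3.2 shows that (b) implies stability in every $H^s$.

It remains to prove the last assertion of Theorem 1.2 when (c) fails. That assertion excludes stability in any $H^s$.

### 5.1. Nearby solutions with a nonzero growth rate

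Let $z_0\notin[0,\infty)$ violate (c′). By Lemma 4.3 and Proposition 4.4, there are $(W_j,P_j)\to(W,P)$ in $\mathcal L$, with hyperbolic zeros $z_j\to z_0$ such that
$$\operatorname{Im}\Omega_j(z_j)\ne0 .$$
If $n$ is even, we translate $z$ by a small real number so that $W_j(0)=0$. This preserves $p$ and changes $\Omega$ by a real multiple of $p$, so it preserves $\operatorname{Im}\Omega_j(z_j)$.

Reversing the definitions of Section 4.1, we obtain admissible polynomials $S_j\to S$, with $F_j\to F$ locally uniformly. Let $\kappa_j\to\kappa$ be the square roots of $z_j\to z_0$ in the upper half-plane. Then $F_j(\kappa_j)=0$ and $S_j(\kappa_j)\ne0$.

By Lemma 2.2 there are $X_j\in\mathcal M(S_j)$ converging to the matrix $X$ of $q$. By Lemma 2.3 they generate $L$-periodic solutions $q_j(t)$. Each $q_j(t)$ stays in one connected component of $\mathcal M(S_j)$. Since $X\mapsto S$ is proper, these components eventually lie in any given neighborhood of $\mathcal T$ in $\mathcal M_n$. Hence, for every $s$,
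$$\sup_{t\in\mathbb R}\operatorname{dist}_{H^s}(q_j(t),\mathcal T)\to0. \tag{5.1}$$

### 5.2. Orbits that leave these solutions

We apply Section 2.3 with $Z=\{\kappa_j,-\bar\kappa_j\}$, specifying only the line at $\kappa_j$. Let $\ell^\pm$ be the eigenlines of $X_j(\kappa_j)$, labeled so that $\pm\operatorname{Im}\Omega_j>0$ at the corresponding points of the curve.

If $\kappa_j$ is imaginary, these lines are real, as required. Indeed, $W_j(z_j)<0$ in that case, so at nearby points of the imaginary axis $N_{q_j}=F_jX_j$ is a real matrix with real eigenvalues.

Put $\hat q_j=\mathcal B(q_j,\ell^+)$. By (B2) and the symmetries, $\hat X_j=DX_jD^{-1}$ is entire. So $\hat q_j\in\mathcal M(S_j)$ by Lemma 2.3. The line
$$\hat\ell^-=\operatorname{ran}D(\kappa_j)=D(\kappa_j)\ell^-$$
is an eigenline of $\hat X_j(\kappa_j)$, with the same eigenvalue as $\ell^-$. By (B1),
$$q_j=\mathcal B(\hat q_j,\hat\ell^-).$$

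Passing to a subsequence, $\hat X_j\to\hat X\in\mathcal M(S)$. The traceless matrix $\hat X(\kappa)$ is nonzero, so it has at most two eigenlines. Fix a real line $\ell$ that is not one of them. For large $j$, it is not an eigenline of $\hat X_j(\kappa_j)$ either.

Since $F_j(\kappa_j)=0$, the monodromy matrix of $\hat q_j$ at $\kappa_j$ is $\pm I$. We may therefore define the $L$-periodic solution
$$\tilde v_j=\mathcal B(\hat q_j,\ell).$$
By Lemma 4.1, solutions of $\psi_t=V\psi$ along $\hat\ell^-$ grow exponentially as $t\to-\infty$, and those along the other eigenline decay. So the distance between the transported lines $\ell(t)$ and $\hat\ell^-(t)$, at $x=0$, tends to zero. The map $\mathcal B$ is uniformly continuous on the compact product of $\mathcal M(S_j)$ with the set of permitted lines. Therefore
$$\tilde v_j(t)-q_j(t)\to0\quad\text{in }C^\infty\text{ as }t\to-\infty. \tag{5.2}$$

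### 5.3. The size of these orbits does not tend to zero

Let $\Pi$ be the orthogonal projection onto $\ell$. Since $\ell$ is real, the dressing matrix of $\tilde v_j$ at $t=x=0$ is
$$D_j=\chi_j\Pi+(I-\Pi).$$
Along a subsequence, $\chi_j$ converges to a Blaschke product $\chi$ with $\chi(\kappa)=0$. By Lemma 2.1 we may also assume that $\tilde v_j(0)\to v$ in $L^2$. Passing to the limit in $N_{\tilde v_j(0)}=F_jD_j\hat X_jD_j^{-1}$, we find
$$(I-\Pi)\,\frac{N_v}F\,\Pi=\frac1\chi\,(I-\Pi)\hat X\,\Pi .$$
The right side has a pole at $\kappa$, because $\hat X(\kappa)$ does not preserve $\ell$. By Lemma 2.3, $v\notin\mathcal T$. Hence there is $\varepsilon_0>0$ such that $\operatorname{dist}_{L^2}(\tilde v_j(0),\mathcal T)\ge\varepsilon_0$ for large $j$.

By (5.1) and (5.2), we can choose $t_j>0$ so that $\tilde v_j(-t_j)$ approaches $\mathcal T$ in $C^\infty$. The solutions $v_j(t)=\tilde v_j(t-t_j)$ have the required properties. Theorem 1.2 is proved. ∎

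### 5.4. Proof of Corollary 1.3

Changing the period to $jL$ leaves $\mathcal T$, $W$ and $p$ unchanged, and replaces $f$ by $\sin(jLp/2)/w$. Note that $p$ is real at the zeros of $W$, since its values there are half-periods.

If all branch points are imaginary, then all zeros of $W$ are real. The set $\{z\in\mathbb R:W\geq0\}$ consists of $g+1$ bands, separated by $g$ gaps. The integral of $dp$ over a gap is both real and imaginary, hence zero. So $P$ has one zero in each gap, and none on the bands.

On the complement of the bands, a branch of $\operatorname{Im}p$ is harmonic, vanishes on the bands, and equals $\operatorname{Im}\sqrt z+o(1)$ at infinity, with $\operatorname{Im}\sqrt z>0$. By the maximum principle it is positive. Thus all zeros of $f$ lie on the bands. By (4.2) they are simple and $W>0$ there. So (c′) holds for every $j$.

Otherwise $W$ has a non-real zero. From it issues an arc of non-real points along which $p$ is real and strictly monotone. For all large $j$ this arc contains a zero of $\sin(jLp/2)/w$, and (c′) fails. ∎

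## 6. Periodic mKdV breathers

### 6.1. Definitions

We write $\operatorname{sn},\operatorname{dn}$ for the Jacobi functions and $K$ for the complete elliptic integral. Let $\alpha,\beta>0$ and $k,m\in(0,1)$ satisfy
$$\alpha^4k=\beta^4(1-m)=:\sigma^2,\qquad L=\frac{4K(k)}\alpha=\frac{2K(m)}\beta, \tag{6.1}$$
with $\sigma>0$. Put
$$r_1=\alpha^2(1+k),\qquad r_2=\beta^2(2-m),\qquad\rho=r_1+r_2 .$$
The KKSH breather is $u=\sqrt2q$, where
$$q=\tfrac12\varphi_x,\qquad\varphi=4\arctan\omega,\qquad\omega=\frac\beta\alpha\operatorname{sn}(\alpha y_1,k)\operatorname{dn}(\beta y_2,m),$$
$$y_1=x+(r_1-3r_2)t+x_1,\qquad y_2=x+(3r_1-r_2)t+x_2 .$$
The two speeds are different. So all shifts $(x_1,x_2)$ are obtained from $(0,0)$ by translations in space and time. We compute at $t=x_1=x_2=0$, where $q$ is even.

### 6.2. The branch points

By [AMP, Theorem 5.1], $q$ solves
$$q_{xxxx}+10qq_x^2+10q^2q_{xx}+6q^5-a_1(q_{xx}+2q^3)+a_2q=0, \tag{6.2}$$
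where, using (6.1), $a_1=2(r_2-r_1)$ and $a_2=\rho^2-32\sigma^2$. Equation (6.2) says that (1.2) holds with $n=4$ and
$$a=\lambda^4+(a_1-2q^2)\lambda^2+h,\qquad c=2q\lambda^3-2(q_{xx}+2q^3-a_1q)\lambda,\qquad b=c_x/\lambda,$$
where $h=4qq_{xx}-2q_x^2+6q^4-2a_1q^2+a_2$.

Taylor expansion gives $q(0)=2\beta$ and $q_{xx}(0)=-2\beta(r_1-3r_2+8\beta^2)$. Also $\sigma^2=\beta^2(r_2-\beta^2)$. So at $x=0$, with $z=\lambda^2$,
$$a=z^2+(a_1-8\beta^2)z+\rho^2,\qquad b=0,\qquad c=4\beta\lambda(z-\rho).$$
It follows that
$$S=(z^2+a_1z+\rho^2)^2-64\sigma^2z^2. \tag{6.3}$$
At $\lambda=0$, system (1.2) gives $(a+ib)_x=i\varphi_x(a+ib)$, and hence
$$h=\rho^2\cos\varphi. \tag{6.4}$$

Since $2\sigma<r_1$ and $2\sigma<r_2$, we have $|a_1\pm8\sigma|<2\rho$. Thus (6.3) has four distinct non-real roots $z$. So $q$ is a multiphase solution with eight branch points, none of them real or imaginary.

By Lemma 2.2, $\mathcal T$ is a surface. We check that it is the torus of shifts. If $q_t=\gamma q_x$ at some time, for a constant $\gamma$, then $Y=V-\gamma U$ solves $Y_x=[U,Y]$. So $Y$ commutes with the monodromy matrix, and is a polynomial multiple of $X$. This is impossible, since $Y$ has degree three. Hence $q_x$ and $q_t$ are independent everywhere. The compact family of shifts is then open in $\mathcal T$, and equals $\mathcal T$.

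### 6.3. Proof of Theorem 1.4

The instability follows from Corollary 1.3. For the stability, it suffices to show that all zeros of $F$ are real.

For real $\lambda$ write $\Delta=\cos\theta$ and $F\sqrt S=\sin\theta$, with $\theta$ smooth. As $q$ has zero mean, $M(0)=I$, and we take $\theta(0)=0$. Multiply the identity $M^{-1}\partial_\lambda M=-\frac i2\int_0^L\Phi^{-1}\sigma_3\Phi\,dx$ by $X(0)$ and take the trace. This gives
$$\theta'(\lambda)=\frac1{2\sqrt S}\int_0^La(x,\lambda)\,dx .$$
In particular $\theta$ is odd. By (2.5), $\theta(\lambda)-\lambda L/2\to2\pi\nu$ as $\lambda\to+\infty$, for an integer $\nu$. From (6.3) we have $\sqrt S\le z^2+a_1z+\rho^2$. Together with (6.4), this yields
$$2\pi\nu=\int_0^\infty\Big(\theta'-\frac L2\Big)d\lambda\ \ge\ -\frac12\int_0^\infty\frac{2\lambda^2\int_{\mathbb T}q^2+\rho^2\int_{\mathbb T}(1-\cos\varphi)}{\sqrt S}\,d\lambda. \tag{6.5}$$

**Lemma 6.1.** $\nu\ge-1$.

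*Proof.* By scaling, take $\beta=1$. Condition (6.1) becomes $16kK(k)^4=(1-m)K(m)^4$, which determines $k$ and $\alpha$ as continuous functions of $m\in(0,1)$. The first integral in (6.5) is continuous in $m$, because its integrand is $O(\lambda^{-2})$ locally uniformly. So $\nu$ is constant, and we may let $m\to1$. Then $k,\alpha\to0$ and $\rho\to1$. Moreover $S/(1+\lambda^2)^4\to1$ uniformly on $\mathbb R$.

We use three standard facts:
$$|\operatorname{dn}'|\le\operatorname{dn},\qquad \operatorname{dn}(x)\operatorname{dn}(K(m)-x)=\sqrt{1-m},\qquad \sqrt{1-m}\,e^{K(m)}\to4 .$$
For $m$ near $1$ they give $\operatorname{dn}(x)\le5e^{-|x|}$ on $|x|\le K(m)=L/2$. By dominated convergence, $\omega$ and $\omega_x$, restricted to this interval, converge in $L^2(\mathbb R)$ to $x\operatorname{sech}x$ and its derivative. Now
$$\int_{\mathbb R}\big((x\operatorname{sech}x)'\big)^2=\int_{\mathbb R}x^2\operatorname{sech}^2x\tanh^2x\le\int_{\mathbb R}x^2\operatorname{sech}^2x=\frac{\pi^2}6 .$$
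Since $q^2\le4\omega_x^2$ and $1-\cos\varphi\le8\omega^2$, both $2\int q^2$ and $\int(1-\cos\varphi)$ are at most $4\pi^2/3+o(1)$. Then (6.5) gives
$$2\pi\nu\ge-\frac{2\pi^2}3\int_0^\infty\frac{d\lambda}{1+\lambda^2}=-\frac{\pi^3}3>-4\pi. \qquad ∎$$

For large $j$, the function $F^2S$ has $4j+2$ zeros in the disk $|\lambda|<(2j+1)\pi/L$. Eight of them are the zeros of $S$, so $F$ has $2j-3$ zeros there.

At the ends of the real diameter, $\theta=\pm(j+\frac12+2\nu)\pi+o(1)$. So $\sin\theta$ has at least $2j+4\nu+1\ge2j-3$ zeros on the diameter. All zeros of $F$ are therefore real, and condition (c) holds. ∎

## 7. Periodic mKdV breathers with nonzero mean

### 7.1. Proof of Theorem 1.5

We prove the result for any number $r$ of phases. Let $\mu>0$, and let $c_1,\dots,c_r\in(0,2\mu^2)$ be distinct numbers with $L\sqrt{2\mu^2-c_j}\in2\pi\mathbb Z$. The constant solution $q_0=\mu/\sqrt2$ has
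$$X_0=-i\lambda\sigma_3+\sqrt2\mu J,\qquad\Delta=\cos\Big(\tfrac L2\sqrt{\lambda^2+2\mu^2}\Big).$$
The non-real multiple zeros of $\Delta^2-1$ all satisfy $-2\mu^2<\lambda^2<0$, and they are all elliptic. They include the points $\kappa_j=i\sqrt{c_j}$, at which $M=\pm I$.

Let $\mathcal T$ be the family of potentials $\mathcal B(q_0,\ell)$, with $Z=\{\kappa_1,\dots,\kappa_r\}$ and $\ell\in(\mathbb{RP}^1)^r$. Each line rotates with its own phase as $x$ and $t$ vary, so changing $\ell$ amounts to shifting the $r$ phases. For $r=2$ these are the breathers of [AMP, Section 7], which are defined by two Bäcklund steps from $u=\mu$.

The potential $\mathcal B(q_0,\ell)$ is generated by
$$X=\prod_j(\lambda^2+c_j)\;DX_0D^{-1}\in\mathcal M_{2r+1},\qquad S=(\lambda^2+2\mu^2)\prod_j(\lambda^2+c_j)^2 .$$
The real matrix $X_0(\kappa_j)$ has negative square, so it preserves no real line. By (B2), $X$ is reduced and $\ker X(\kappa_j)=\operatorname{ran}D(\kappa_j)$. By (B1), these kernels determine $D$, and hence $\ell$.

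Thus $\ell\mapsto X$ is a continuous injection of an $r$-torus into the reduced part of $\mathcal M(S)$. By Lemma 2.2 that part is an $r$-dimensional manifold. By invariance of domain, $\mathcal T$ is open and closed in $\mathcal M(S)$. The discriminant is still $\Delta$, so every non-real zero of $F$ is elliptic. Proposition 3.1 and Lemma 3.2 now give the result. ∎

### 7.2. Final comments

The stability proof is by compactness. It does not give a linear relation between $\delta$ and $\varepsilon$, as the variational argument of [AM] does on the line. The necessity of condition (c) is proved only when $S$ has simple zeros. For polynomials with multiple zeros, such as those of this section, we have proved only the sufficient condition of Proposition 3.1.
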